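\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\dv}{div}
\newcommand{\sub}[1]{\par\vspace{0.3cm}{\bf #1}}
\newcommand{\st}[1]{\par\vspace{0.1cm}{\bf #1}}

\begin{document}

\begin{center}
\large\bf Birational geometry \\
of arbitrary smooth Fano hypersurfaces of index two
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
Let $V$ be any smooth complex hypersurface of degree $M\geq 12$ in
$\PP^{M+1}$. We show that the pencils of hyperplane sections are the only
fibrations of $V$ into uniruled varieties, and that $V$ has no other
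$\QQ$-factorial terminal Fano model of Picard number one. This removes the
genericity assumption from a theorem of Pukhlikov, in a range of dimensions
containing the original one. We also show that the equality case of his
conjecture for higher index is false.
\end{quote}

\section*{Introduction}

{\bf 0.1. The main result.} Let $V\subset\PP=\PP^{M+1}$ be a smooth complex
hypersurface of degree $M$ and $H$ its hyperplane class, so that $K_V=-2H$.
For a linear subspace $P\subset\PP$ of codimension two, let
$\pi_P\colon V\dashrightarrow\PP^1$ be the projection from $P$. Pukhlikov
\cite{P16} proved that these are the only structures of a rationally
connected fibre space on $V$, provided that $V$ is Zariski general and
$M\geq14$ (in the journal version, $M\geq 16$). We prove that smoothness is
enough.

\st{Theorem 1.} {\it Let $V\subset\PP^{M+1}$ be any smooth hypersurface of
degree $M\geq12$, and let $\chi\colon V\dashrightarrow Y$ be a birational map
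onto a projective variety.

{\rm (i)} Let $\lambda\colon Y\to S$ be a morphism onto a normal projective
variety of positive dimension, with irreducible uniruled general fibre. Then
$\lambda\circ\chi=\beta\circ\pi_P$ for a subspace $P$ of codimension two and
an isomorphism $\beta\colon\PP^1\to S$.

{\rm (ii)} If $Y$ is a $\QQ$-factorial terminal Fano variety of Picard number
one, then $\chi$ is an isomorphism.}

\st{Corollary 1.} {\it No such $V$ is rational, or birational to a Mori fibre
space with base of dimension at least two. Moreover,
$\mathop{\rm Bir}V=\mathop{\rm Aut}V$.}

\st{Remark 1.} Theorem 1 fails for $M=4$: a smooth quartic fourfold containing
a plane is fibred into cubic surfaces over $\PP^2$. The natural expectation is
that it holds for all $M\geq5$. We do not settle the cases $5\leq M\leq11$.

\vspace{0.1cm}
Now let $V_d\subset\PP$ be smooth of degree $d$, where
$[(M+5)/2]\leq d\leq M$, and let $r=M+2-d$ be its index. Conjecture 1 in the
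2013 version of \cite{P16} says that the base of a rationally connected
fibration of $V_d$ has dimension at most $r-1$, with equality only for linear
projections. The equality case fails for a simple reason, and the obvious
repair fails too.

\st{Proposition 1.} {\it {\rm (i)} If $r\geq3$, every $V_d$ has a rationally
connected fibration over a base of dimension $r-1$ which is not a linear
projection.

{\rm (ii)} If $3d\leq2M+2$, then for some smooth $V_d$ the conjecture stays
false even if, in the case of equality, one only asks that the general fibre
be a linear section.}

\sub{0.2. Conventions and the use of smoothness.} Except in Subsection 1.2,
$M\geq 12$. A {\it mobile boundary} on $V$ is $\Sigma=\frac1m{\cal L}$, where
${\cal L}\subset|mH|$ has no fixed components. Thus $\Sigma$ has class $H$,
and its multiplicities are those of ${\cal L}$ divided by $m$. Its
self-intersection is $Z=m^{-2}(D_1\circ D_2)$, for general
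$D_1,D_2\in{\cal L}$.

A {\it valuation} is a positive rational multiple of $\ord_E$, for a prime
divisor $E$ on a birational model. Its log discrepancy is $A(v)$. Since
$\ord_E$ is a limit of monomial valuations centred at any given point of $E$
on a log resolution, log canonicity (lc) can be tested on valuations centred
at closed points. We use freely inversion of adjunction and the connectedness
principle \cite{KM}, as well as multiplier ideals, Nadel vanishing and
Castelnuovo--Mumford regularity \cite{Laz}. We also use three known facts.

\vspace{0.1cm}
(S1) The Gauss map of $V$ is finite. So each hyperplane section has isolated
singularities, and by Grothendieck's theorems its class group is
${\mathbb Z}H$. Also, at a general point $q$ of any subvariety $Q\subset V$,
the kernel of the second fundamental form ${\rm II}_q$ of $V$ meets $T_qQ$
trivially.

(S2) An effective $\QQ$-cycle of codimension $k<M/2$ on $V$ has class $bH^k$,
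with $b\in{\mathbb Z}$ if the cycle is integral. Its multiplicity is at most
$b$ outside a closed set of dimension less than $k$
\cite[Proposition 5]{P02}.

(S3) Cutting an effective cycle of positive dimension in $\PP^N$ by a general
hyperplane preserves its multiplicity at every point of the section. For a
general hyperplane through a given point, this holds at all but finitely many
points. Indeed, the pairs $(q,\Pi)$ such that the hyperplane $\Pi$ contains a
component of the tangent cone at $q$ form a family of dimension at most $N-1$.

\sub{0.3. Outline of the proof.} Theorem 1 follows from three statements about
a mobile boundary $\Sigma$. Call an irreducible subvariety $B\subset V$ of
codimension two {\it maximal} if $\mult_B\Sigma>\frac12$.

\st{Theorem 2.} {\it A maximal subvariety has the form $V\cap P$, with $P$ a
linear subspace of codimension two.}

\st{Theorem 3.} {\it If there is no maximal subvariety, then $(V,2\Sigma)$ is
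canonical.}

\st{Theorem 4.} {\it Let $B$ be maximal, with $\nu=\mult_B\Sigma<1$. Let $W$ be
a resolution of the blow up of $B$, and $\Sigma_W$ the strict transform of
$\Sigma$. Then $K_W+\frac1{1-\nu}\Sigma_W$ has Iitaka dimension one.}

\vspace{0.1cm}
Section 1 deduces Theorem 1 and proves Proposition 1. Section 2 proves
Theorem 2. Section 3 collects inequalities for valuations, which are used to
prove Theorem 3 in Section 4 and Theorem 4 in Section 5.

The key point of Section 4 is that $(V,c\Sigma)$ stays log terminal outside a
curve well beyond $c=2$. The reason is that the multiplier ideals involved
are generated in degree less than $M$ and yet contain the equation of the
smooth hypersurface $V$. In Section 5 the fibres may be cones, and we replace
estimates on a single fibre by Nadel vanishing over a curve.

\sub{0.4. Earlier work.} The first result of this type in arbitrary dimension
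concerns general double spaces of index two \cite{P10}. General hypersurfaces
were treated in \cite{P16}. Quadratic singularities were allowed in
\cite{P20}, again for $M\geq16$ and under conditions of general position. In
index one, all smooth hypersurfaces of dimension at least three are known to
be birationally superrigid \cite{dF}.

Several ideas below are borrowed. The division into Theorems 2--4 and the
secant cones of Section 2 come from \cite{P16}. Lemma 3.1 is a valuative form
of inequalities of Corti \cite{Co} and of de Fernex, Ein and Musta\c{t}\u{a}
\cite{dFEM}. Projecting the self-intersection to a hypersurface goes back to
\cite{P02}. Playing Nadel vanishing against a count of monomials is Zhuang's
method \cite{Zh}. The distribution of the excess among the fibres in
Subsection 5.1 follows Pukhlikov's supermaximal singularities \cite{P13}.
Lemma 4.1 is in the spirit of the generalized principal ideal theorem
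\cite{EE}.

\section{Structures of a fibre space}

Here we derive Theorem 1 from Theorems 2--4, and then give the examples of
higher index.

\sub{1.1. Proof of Theorem 1.} Let $\Sigma$ come from a very ample system on
$S$ in case (i), and on $Y$ in case (ii). Let $W$ be a sufficiently high common
resolution of $V$ and $Y$. By (S2), $\mult_B\Sigma\leq1$ for each maximal $B$.

(i) The fibres of $W\to S$ contain a covering family of curves on which $K_W$
is negative and $\Sigma_W$ is trivial. So $K_W+c\Sigma_W$ is $\QQ$-effective
for no $c$. By Theorems 2--4 there is $B=V\cap P$ with $\mult_B\Sigma=1$. On
the blow up of $B$, the strict transform of $\Sigma$ then has the class of a
fibre of $\pi_P$, so $\lambda\circ\chi$ factors through $\pi_P$. The induced
map $\PP^1\to S$ has degree one, because the general fibre of $\lambda$ is
irreducible.

(ii) The divisor $K_W+c\Sigma_W$ is the pull back of $K_Y+c\Sigma_Y$ plus an
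effective divisor $G$ whose components are all the divisors exceptional over
$Y$. Its Iitaka dimension is therefore $-\infty$, $0$ or $M$. Since $\Sigma$
is not composed with a pencil, Theorems 2 and 4 show that there is no maximal
subvariety.

By Theorem 3, $K_W+2\Sigma_W$ is equivalent to an effective divisor
exceptional over $V$. So it has Iitaka dimension zero, and that divisor is
$G$. Thus every divisor exceptional over $Y$ is exceptional over $V$. The
Picard numbers agree, so $\chi$ is an isomorphism in codimension one. It
identifies the anticanonical rings, hence is an isomorphism. Q.E.D.

\sub{1.2. Proof of Proposition 1.} (i) Take the map to $(\PP^1)^{r-1}$ given by
$r-1$ general pencils of hyperplanes. Its general fibre is a smooth Fano
hypersurface. The linear spans of the fibres meet in a subspace of codimension
$2r-2>r$, so the map is not a linear projection.

(ii) Put $k=d-r$, so that $2\leq k\leq d/2-1$. The hypersurface
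$$
x_2x_0^{d-1}+x_1y_2^{d-1}+\sum_{i=3}^rx_iy_i^{d-1}+\sum_{i=1}^rx_i^d
+\sum_{i=1}^kz_i^d=0
$$
in $\PP^{M+1}$ is smooth. Map it to $\PP^{r-1}$ by
$(x_1^2:x_0x_2:\dots:x_0x_r)$. A general fibre lies over a conic
$(x_0:\dots:x_r)=(1:u:t_2u^2:\dots:t_ru^2)$ and has degree $2d$. It is
birational to a divisor $X\in|dH|$ in a $\PP^{d-1}$-bundle over the conic. This
bundle has canonical class $-dH$, so $K_X=0$. The singular points of $X$ lie in
$\{z_1=\dots=z_k=0\}$, so $X$ is normal, and being connected it is irreducible.

In the chart $x_0=1$ give $u,y_2,z_i$ the weights
$\frac12,\frac1{2(d-1)},\frac1d$. The equation of $X$ has weight $1$, and the
weights sum to at most $1$. By inversion of adjunction, $X$ is not canonical.
Hence the canonical class of a resolution is not pseudoeffective, and $X$ is
uniruled \cite{BDPP}. The relative maximal rationally connected fibration now
either has a base of dimension greater than $r-1$, or has fibres of degree
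$2d$. Q.E.D.

\section{Maximal subvarieties of codimension two}

We prove Theorem 2 by the secant construction of \cite[Section 2]{P16}, with
(S1) in place of the regularity conditions used there.

\sub{2.1. General secants.} Let $B$ be maximal, of class $bH^2$. If $B$ lies in
a hyperplane section $F$, then $B\sim bH$ on $F$. Restricting $\Sigma$ to $F$
gives $b\mult_B\Sigma\leq1$, so $b=1$ and we are done. Suppose from now on that
$B$ spans $\PP$.

\st{Lemma 2.1.} {\it The secant lines of $B$ sweep out $\PP$. A general secant
$[q_1,q_2]$ meets $\Bs\Sigma$ only at $q_1$ and $q_2$.}

\st{Proof.} The section of $B$ by a general $\PP^5$ is a non-degenerate surface
of degree $bM$. By (S2) and (S3) its multiplicities are at most $b$. So it is
neither a cone nor the Veronese surface, and by Severi's theorem \cite{Sev} its
secants fill $\PP^5$.

For the second claim cut by a general $\PP^4$, so that $B$ and $\Bs\Sigma$
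become curves. If a general secant met $\Bs\Sigma$ at a third point, it would
move in a cone of secants with vertex at that point. The tangent plane of a
cone is constant along a ruling. So two general tangent lines of our curve
would meet, and the curve would be planar. But it spans $\PP^4$. Q.E.D.

\sub{2.2. Limits of secants.} Let ${\cal B}$ be the normalization of the closure
of the set of triples $(q_1,q_2,[q_1,q_2])$ with $q_1\neq q_2$ in $B$. It has
dimension $2M-4$. The universal line ${\cal U}\to{\cal B}$ has two sections
$\sigma_1,\sigma_2$ and a surjection $e\colon{\cal U}\to\PP$. Write
$$
e^*V=\sigma_1+\sigma_2+{\cal R}.
$$
Since $B$ lies in no tangent hyperplane of $V$, the effective divisor
${\cal R}$ contains neither section.

\st{Lemma 2.2.} {\it The points of ${\cal B}$ over which ${\cal R}$ meets
$\sigma_i$, and for which $q_i\in\Sing B$, form a set of codimension at least
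two.}

\st{Proof.} Take $i=1$. For $q_1\neq q_2$ the conditions are $q_1\in\Sing B$ and
$q_2\in B\cap T_{q_1}V$, which have codimension two.

For $q_1=q_2=q$ the line has contact at least three with $V$, so its direction
lies in the cone $\{{\rm II}_q=0\}\subset T_qV$. Suppose that such points form
a component of dimension $2M-5$, lying over $Q\subset\Sing B$. Then
$\dim Q\geq M-4$. By (S1), at a general $q\in Q$ the cone $\{{\rm II}_q=0\}$ is
an irreducible quadric. Counting dimensions, we get $\dim Q=M-3$, and this
quadric is a component of the cone $K_q$ of all limits of secants at $q$.

The cone $K_q$ is invariant under translation by $T_qQ$. Indeed, $Q$ is a
divisor on $B$. So the normalization of $B$ is smooth at each point over $q$,
and each $\zeta\in T_qQ$ lifts to a tangent vector $\tilde\zeta$ there. Let
$c_n(q_{2,n}-q_{1,n})\to\xi$, with $q_{i,n}\to q$. Moving a lift of $q_{2,n}$ by
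$\tilde\zeta/c_n$ in local coordinates changes the limit to $\xi+\zeta$.

Hence the quadric is invariant too, that is, $T_qQ\subset\ker{\rm II}_q$. This
contradicts (S1). Q.E.D.

\sub{2.3. Proof of Theorem 2.} Take a general $p\in\PP$, and a general complete
intersection curve in a component of $e^{-1}(p)$. Its image in ${\cal B}$
avoids the sets of Lemma 2.2. Pull ${\cal U}$ back to the normalization of this
curve. We get a smooth ruled surface with distinct sections
$\sigma_1,\sigma_2$, a residual divisor $R$, and a section contracted to $p$.

Since $p\notin V$, the last section is disjoint from $\sigma_1$, $\sigma_2$ and
$R$. So $R$ contains no fibre, and if $h$ is the pull back of $H$, then
numerically
$$
\sigma_1\equiv\sigma_2\equiv h,\qquad R\equiv(M-2)h,\qquad h^2>0.
$$
By Lemma 2.1, no component of $R$ maps into $\Bs\Sigma$.

Let $D\in{\cal L}$ be general, and put $\mu=\mult_BD$. Each point of
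$R\cap(\sigma_1\cup\sigma_2)$ maps to a smooth point of $B$, where the equation
of $D$ lies in $I_B^{\mu}$. The ideal of $B$ in $\PP$ pulls back into
$\OO(-\sigma_1-\sigma_2)$. Therefore
$$
m\,(h\cdot R)\geq\mu\,((\sigma_1+\sigma_2)\cdot R)=2\mu\,(h\cdot R).
$$
So $\mult_B\Sigma\leq\frac12$, a contradiction. Q.E.D.

\section{Infinitely near singularities. I.\\ Inequalities for a valuation}

In this section we split a log discrepancy into weights, and compare the
weights with global data.

\sub{3.1. Weights.} Let $v=a\ord_E$, and let $\omega$ be a rational $p$-form.
Define $v(\omega)$ as $a$ times the order of $\omega$ along $E$ as a section of
$\Omega^p(\log E)$. This number does not change if we extend $v$ to a finite
extension of the function field. We have $v(dg)\geq v(g)$ and
$v(\omega\wedge\omega')\geq v(\omega)+v(\omega')$. A local generator of the
canonical sheaf has value $A(v)$.

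Let $v$ be centred at a smooth point $x$ with local coordinates
$y_1,\dots,y_N$. Define the {\it weights} $w_i$ by
$$
w_i+\dots+w_N=v(dy_i\wedge\dots\wedge dy_N),\qquad\text{so that}\quad
\sum w_i=A(v).
$$
If $\alpha$ is algebraic over $\CC(y_{i+1},\dots,y_N)$, then replacing $y_i$ by
$y_i-\alpha$ does not change this form. Hence
\begin{equation}\label{root}
v(y_i-\alpha)\leq w_i .
\end{equation}
In particular $w_i\geq v(y_i)>0$. On a projective variety, {\it general
coordinates} are $y_i=\ell_i/\ell_0$, where the $\ell_i$ are general linear
forms subject to $\ell_1(x)=\dots=\ell_N(x)=0$.

\st{Lemma 3.1.} {\it {\rm (a)} If a power series $g(y_i,\dots,y_N)$ has order
$k$ on the $y_i$-axis, then $v(g)\leq kw_i$.

{\rm (b)} Let $g_1,g_2$ be non-zero on the $y_1$-axis, and let $R$ be the
resultant of their Weierstrass polynomials in $y_1$. Then
$v(g_1)v(g_2)\leq w_1v(R)$.

{\rm (c)} If $x$ is an isolated zero of $g_1,\dots,g_N$, with intersection
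number $\mu$, then $\prod v(g_i)\leq\mu\prod w_i$.

{\rm (d)} In general coordinates, $w_1$ does not depend on their choice, and
$v(\partial g/\partial y_i)\geq v(g)-w_1$ for all $i$.}

\st{Proof.} In (a) and (b), Weierstrass preparation and truncation reduce us to
monic polynomials with polynomial coefficients. Factoring them, we get (a) from
(\ref{root}). Let $\alpha$ and $\beta$ be roots of $g_1$ and $g_2$. The numbers
$p=v(y_1-\alpha)$ and $q=v(y_1-\beta)$ lie in $[0,w_1]$, so
$v(\alpha-\beta)\geq\min(p,q)\geq pq/w_1$. Summing over all pairs gives (b).

By (\ref{root}) and induction, a polynomial with lexicographically leading
monomial $\prod y_i^{k_i}$ has value at most $\sum k_iw_i$. So the ideal
$\{v\geq\lambda\}$ has colength at least $\lambda^N/(N!\prod w_i)$. In (c) we
may take powers and assume that all $v(g_i)$ equal $\lambda$. Then
$(g_1,\dots,g_N)^k\subset\{v\geq k\lambda\}$, and we let $k\to\infty$.

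In general coordinates, $dy_2\wedge\dots\wedge dy_N$ has the least value among
all $(N-1)$-forms regular at $x$, namely $A(v)-w_1$. Wedging $dg$ with such
forms gives (d). Q.E.D.

\vspace{0.1cm}
In general coordinates, the order of $R$ on the $y_2$-axis is the multiplicity
of the cycle $\{g_1=g_2=0\}$. So a mobile boundary $\Sigma$ with
self-intersection $Z$ satisfies
\begin{equation}\label{loc}
v(\Sigma)\leq w_1\mult_x\Sigma,\qquad v(\Sigma)^2\leq w_1w_2\mult_xZ .
\end{equation}
In particular, its lc threshold at $x$ is at least $2/\sqrt{\mult_xZ}$.

\sub{3.2. Global estimates.} Let $X\subset\PP^{M+1-j}$ be a smooth linear
section of $V$ of dimension $N=M-j$, where $0\leq j\leq2$. Then $K_X=(j-2)H$.

\st{Lemma 3.2.} {\it Let $\JJ$ be the multiplier ideal of an effective boundary
of class $cH$ on $X$, with $c<3$. Suppose that $\JJ$ defines a subscheme $T$ of
dimension at most $k$. Then the ideal sheaf of $T$ in $\PP^{M+1-j}$ is
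$(j+k+2)$-regular.}

\st{Proof.} For $t\geq j+1$, the sheaves $\JJ(t)$ and $\OO_X(t)$ have no higher
cohomology. So forms of degree $t$ surject onto $H^0(\OO_T(t))$, and
$H^i(\OO_T(t))=0$ for $i>0$. For $i>k$ the last group vanishes for every $t$.
These are the required vanishings. Q.E.D.

\vspace{0.1cm}
Let $\Sigma$ be a mobile boundary of class $H$ on $X$. Let $v$ be centred at
$x\in X$, with $v(\Sigma)=1$, and take its weights in general coordinates. For
$k=0,1$ put
$$
\eps_k=\sup\{v(\Lambda)/e\ :\ \Lambda\subset|eH|,\ \dim\Bs\Lambda\leq k\}.
$$
These numbers are finite, and $0<\eps_0\leq\eps_1$.

\st{Proposition 3.1.} {\it {\rm (i)} If $c<3$ and $(X,c\Sigma)$ is klt outside
a set of dimension at most $k$, then $(c+j+k-1)\eps_k\geq c-A(v)$.

{\rm (ii)} We have $\eps_1^{N-3}\eps_0\leq M\prod w_i$.

{\rm (iii)} If $Z$ has multiplicity at most one outside a finite set, then
$(M-1)\eps_0\geq w_1^{-1}-w_1$.}

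\st{Proof.} (i) Take $\Lambda$ as in the definition of $\eps_k$, and
$0<\theta<3-c$. Put $\JJ=\JJ(c\Sigma+\frac\theta e\Lambda)$. By Lemma 3.2,
$\JJ(j+k+2)$ is globally generated. Hence
$$
(j+k+2)\eps_k\geq v(\JJ)\geq c+\theta\,v(\Lambda)/e-A(v).
$$
Now let $v(\Lambda)/e\to\eps_k$ and $\theta\to3-c$.

(ii) Intersect $D_1$ and $D_2$ with $N-3$ general members of a system whose
base locus has dimension at most one. Then intersect with a general member of
a system with finite base locus. The result is finite, so Lemma 3.1(c) and
B\'ezout's theorem apply.

(iii) Project $D_1\circ D_2$ from the general line
$\{\ell_0=\ell_2=\dots=\ell_N=0\}$. The image is a hypersurface
$G(\ell_0,\ell_2,\dots,\ell_N)=0$ of degree $Mm^2$. By Lemma 3.1(b),
$v(G)\geq m^2/w_1$. By Lemma 3.1(d) and Euler's formula, the partial
derivatives of $G$ of order $m^2$ have value at least $m^2(w_1^{-1}-w_1)$. They
have degree $(M-1)m^2$. Let $\Lambda$ be the system they span as the line
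varies.

Fix $q\in X$ with $\mult_qZ\leq1$. For a line which is general with respect to
$q$, the multiplicity of $G$ at the image of $q$ is $m^2\mult_qZ\leq m^2$. So
one of the derivatives does not vanish at $q$. Thus $\Bs\Lambda$ is finite.
Q.E.D.

\section{Infinitely near singularities. II.\\ No maximal subvariety}

In this section we prove Theorem 3, so $\Sigma$ has no maximal subvariety. Let
$c_k$ be the infimum of $A(v)/v(\Sigma)$ over the valuations whose centre on
$V$ has dimension at least $k$. For $c<c_k$, the pair $(V,c\Sigma)$ is klt
outside a set of dimension less than $k$.

\sub{4.1. Centres of large dimension.} Let $f$ be the equation of $V$.

\st{Lemma 4.1.} {\it Suppose that $f=\sum_{i=0}^{M+1}x_ig_i$, where the forms
$g_i$ vanish on an irreducible subvariety $Q\subset V$. Then at a general point
of $Q$ the differentials $dg_i$ span a space of dimension at least
$\dim Q+1$.}

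\st{Proof.} Let $\rho$ be that dimension, and $\widehat Q$ the affine cone over
$Q$. Take the closure in $\widehat Q\times\CC^{M+2}$ of the set of pairs
$(p,y)$ with $p$ general and $\sum y_i\,dg_i(p)=0$. It is irreducible of
dimension $\dim\widehat Q+M+2-\rho$, and it contains the origin. So its
intersection with $\{y=p\}$ has dimension at least $\dim\widehat Q-\rho$. On
this intersection $df(p)=0$, and smoothness forces $p=0$. Q.E.D.

\st{Proposition 4.1.} {\it We have $c_3\geq\frac52$. In addition,
$c_4\geq\frac83$ or $c_2\geq\frac52$.}

\st{Proof.} {\it Case 1: $c_{M-2}\geq3$.} Let $v$ have centre $Q$ of dimension
$k\geq3$, with $v(\Sigma)=1$ and $A(v)<c<3$. The scheme defined by
$\JJ=\JJ(c\Sigma)$ contains $Q$ and has dimension at most $M-3$. By Lemma 3.2,
its ideal in $\PP$ is $(M-1)$-regular. So $f=\sum x_ig_i$ with all $g_i$ in
that ideal. By Lemma 4.1, at a general point $q\in Q$ the ideal $\JJ$ contains
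$k$ functions with independent differentials on $V$.

Let $h_1,\dots,h_{k-2}$ be general linear combinations of these functions.
Their differentials cut the tangent cone of $Z$ properly. So the restriction of
$Z$ to the smooth germ $\{h_1=\dots=h_{k-2}=0\}$ has multiplicity
$\mult_qZ\leq1$, by (S2). By (\ref{loc}) and inversion of adjunction, the pair
$(V,2\Sigma+\sum\dv h_i)$ is lc at $q$. Since $v(h_i)>c-A(v)$, we get
$$
A(v)\geq2+(k-2)(c-A(v)).
$$
Letting $c\to3$ gives $A(v)\geq3-\frac1{k-1}$. Hence $c_3\geq\frac52$ and
$c_4\geq\frac83$.

\vspace{0.1cm}
{\it Case 2: the threshold $c_B$ of $\Sigma$ at the generic point of some $B$
of codimension two is less than $3$.} Put $e=\mult_BZ\leq1$. Let $v$ be centred
at a general point of $B$, with $v(\Sigma)=1$. By (\ref{loc}), $w_1\geq2$ and
$A(v)\geq w_1+1/(ew_1)$. This is at least $\frac52$, and at least $3$ if
$e\leq\frac12$. So $c_B\geq\frac52$ and $e>\frac12$. In particular, $B$ has
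class $H^2$.

We claim that $B$ is a linear section. By (S2), $\dim\Sing B\leq1$. So a
general $\PP^5$ cuts out a smooth surface $T$ of degree $M$ on $B$. Let
${\cal N}$ be its normal bundle in $V\cap\PP^5$, and put
$y=c_1({\cal N}(-1))\cdot H$. The self-intersection formula gives
$c_2({\cal N})=M$, whence $c_2({\cal N}(-1))=-y$. The bundle
${\cal N}_{T/\PP^5}(-1)$ is globally generated, and is an extension of
$\OO(M-1)$ by ${\cal N}(-1)$. So its second Chern number $(M-2)y$ is
non-negative. The sectional genus $g$ of $T$ satisfies $2g-2=M(M-3)+y$. A curve
of degree $M$ and of such genus is planar, which proves the claim. Thus $B$ is
a factorial hypersurface in $\PP^{M-1}$, with $K_B=0$.

Now let $v$ have centre $Q$ of dimension at least two. If $Q\not\subset B$, then
(S2) applied to $Z-eB$ gives $\mult_QZ<\frac12$. Hence
$A(v)/v(\Sigma)\geq2\sqrt2>\frac83$.

Suppose that $Q\subset B$ and $A(v)<c_Bv(\Sigma)$. We use inversion of
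adjunction for the lc centre $B$ of $(V,c_B\Sigma)$ \cite[Theorem 1.2]{FH}. It
gives a resolution $p\colon B'\to B$ and a formula
$$
p^*\bigl((K_V+c_B\Sigma)|_B\bigr)\sim_{\QQ}K_{B'}+\Gamma+L,
$$
where $L$ is nef and $p_*\Gamma$ is effective. Moreover, the components of
$\Gamma$ with coefficient greater than one map onto the intersection of $B$
with the non-lc locus of $(V,c_B\Sigma)$.

For small $\eta>0$ choose an effective $G\sim_{\QQ}L+\eta p^*H$. Then
$D=p_*(\Gamma+G)$ is effective of class $\delta H$, where
$\delta=c_B-2+\eta<1$, and $(B,D)$ is not lc along $Q$. Apply (S2) to $D$ as a
cycle of codimension three on $V$. It shows that $(B,D)$ is klt outside a set
of dimension at most two. So $\dim Q=2$.

Cut $B$ by two general hyperplanes, and let $q$ be a point of $Q$ on the
section. It is a smooth point, and an isolated non-klt point. A general
projection of the section to $\PP^{M-4}$ is \'etale at $q$, and its fibre
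through $q$ contains no other point of $D$. So the image of $D$ is a divisor of
degree $\delta M$ with an isolated non-klt point. Adding a general hyperplane
makes the non-klt locus disconnected. The connectedness principle now gives
$\delta M\geq M-4$, so $c_B\geq3-\frac4M\geq\frac83$.

We have shown that $c_3\geq\min(c_B,2\sqrt2)$, and that $c_2\geq c_B$ if
$c_B<\frac83$. Q.E.D.

\sub{4.2. Centres of dimension two.}

\st{Proposition 4.2.} {\it We have $c_2\geq2.36$.}

\st{Proof.} Otherwise $c_3\geq\frac52$, $c_4\geq\frac83$, and some valuation
centred on a surface has $v(\Sigma)=1$ and $A(v)<2.36$. Cut by two general
hyperplanes. We get such a valuation centred at a point $x$ of a smooth section
$X$, with $j=2$ and $\mult_xZ\leq1$. Letting $c\to\frac52$ and $c\to\frac83$ in
Proposition 3.1(i) gives
$$
\eps_0\geq\frac{5-2A(v)}7>0.04,\qquad\eps_1\geq\frac{8-3A(v)}{14}>0.0657 .
$$
By (\ref{loc}), $s=(w_1+w_2)/2\geq1$. Therefore
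$$
\prod w_i\leq s^2\Bigl(\frac{2.36-2s}{M-4}\Bigr)^{M-4}
\leq\Bigl(\frac{0.36}{M-4}\Bigr)^{M-4}\leq0.045^{M-4}.
$$
Proposition 3.1(ii) now gives $\frac89\cdot1.46^{M-5}\leq M$. This is false for
$M\geq12$, because $1.46^7>14$. Q.E.D.

\sub{4.3. Proof of Theorem 3.} Suppose that $(V,2\Sigma)$ has a non-canonical
centre $Q$. It is not of codimension two, since there is no maximal subvariety.
So the $4n^2$-inequality \cite[Chapter 2]{P13} gives $\mult_QZ>1$, and
$\dim Q\leq1$ by (S2).

Put $j=1+\dim Q$. Let $X$ be the section of $V$ by $j$ general hyperplanes
through a general point $x\in Q$. By inversion of adjunction, $(X,2\Sigma)$ is
not lc at $x$. For $c<c_{j+1}$, the pair $(X,c\Sigma)$ is klt outside a finite
set. So there is a valuation $v$ on $X$ centred at $x$, with $v(\Sigma)=1$ and
$A(v)<2$. Write $w=w_1$. By Proposition 3.1(ii),
\begin{equation}\label{fin}
\eps_0^{N-2}\leq Mw\Bigl(\frac{2-w}{N-1}\Bigr)^{N-1},\qquad N=M-j .
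\end{equation}
The right hand side decreases for $w\geq2/N$.

Let $Q$ be a curve. Then $\mult_x\Sigma\leq1$ by (S2), so $w\geq1$.
Propositions 3.1(i) and 4.1 give $\eps_0\geq\frac17$. Now (\ref{fin}) implies
$(\frac{M-3}7)^{M-4}\leq\frac M{M-3}$, which is false.

Let $Q$ be a point. By (S2) and (S3), Proposition 3.1(iii) applies. Together
with Propositions 3.1(i) and 4.2, it gives
$$
\eps_0\geq\frac{1-w^2}{(M-1)w},\qquad\eps_0\geq\frac{0.36}{2.36}=\frac9{59}.
$$
Put $\bar w=(2-w)/(M-2)$. The right hand side of (\ref{fin}) equals
$\frac M{M-2}\,w(2-w)\,\bar w^{M-3}$.

If $w\leq0.45$, this is at most $0.837\,\bar w^{M-3}$, so $\eps_0<\bar w$. But
the first bound gives
$$
\frac{\eps_0}{\bar w}\geq\frac{10}{11}\cdot\frac{1-w^2}{w(2-w)}
\geq\frac{10}{11}\cdot\frac{0.7975}{0.6975}>1 .
$$
If $w\geq0.45$, then (\ref{fin}) and the second bound give
$$
1\leq0.837\Bigl(\frac{59}9\cdot\frac{1.55}{M-2}\Bigr)^{M-3}.
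$$
For $M\geq13$ the bracket is less than one. For $M=12$ the right hand side is
less than $0.837\cdot1.017^9<0.98$. This contradiction proves Theorem 3. Q.E.D.

\section{Infinitely near singularities. III.\\ A maximal linear section}

In this section we prove Theorem 4.

\sub{5.1. Reduction to one fibre.} By Theorem 2, $B=V\cap P$. Let
$V^+\subset V\times\PP^1$ be the blow up of $B$, with exceptional divisor
$E_B$. Its fibres $F_p$, $p\in\PP^1$, are hyperplane sections of $V$, so $V^+$
is normal and Gorenstein. Their class is $F=H-E_B$, and $K_{V^+}=-H-F$. Let
$\Sigma^+$ be the strict transform of $\frac1{1-\nu}\Sigma$. Then
$$
\Sigma^+\sim_{\QQ}H+lF,\qquad K_{V^+}+\Sigma^+\sim_{\QQ}(l-1)F,\qquad
l=\frac\nu{1-\nu}>1 .
$$
By Bertini's theorem, a general member of $\Sigma^+$ contains no fibre.

Write the self-intersection of $\Sigma^+$ as $Z^h+\sum Z_p$, where $Z^h$ is
horizontal and $Z_p\subset F_p$ has degree $l_pM$. Intersecting with $H^{M-2}$
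gives $\sum l_p\leq2l+1$. Put
$$
\gamma_p=\tfrac14\max(0,\,l_p-3),\qquad\text{so that}\quad
\sum\gamma_p\leq\tfrac12(l-1).
$$

\st{Proposition 5.1.} {\it Every prime divisor $E$ exceptional over $V^+$
satisfies}
\begin{equation}\label{rel}
A(E)-1\geq\ord_E\Sigma^+-\sum\gamma_p\ord_EF_p .
\end{equation}

This implies Theorem 4. Indeed, $K_W+\frac1{1-\nu}\Sigma_W$ is then equivalent
to $(l-1-\sum\gamma_p)F$ plus an effective divisor, while its direct image on
$V^+$ is $(l-1)F$.

Fix $p$, and a coordinate $t$ on $\PP^1$ vanishing at $p$. As cycles on $V$,
$\Sigma^+|_{F_p}$, $Z_p$ and $Z^h\circ F_p$ have classes $H^2$, $l_pH^2$ and
$H^3$. So (S2) gives
\begin{equation}\label{mults}
\begin{array}{ll}
\mult_q\Sigma^+|_{F_p}\leq1,\quad\mult_qZ_p\leq l_p&\text{outside a curve},\\
\mult_q(Z^h\circ F_p)\leq1&\text{outside a surface}.
\end{array}
\end{equation}

\sub{5.2. Counting monomials over a curve.} Let $0\in C$ be a germ of a smooth
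curve with local parameter $\pi$. Let $\varphi\colon\XX\to C$ be a family of
hypersurfaces of degree $M$ in $\PP^{M-j}$, where $j=1$ or $2$. Assume that the
special fibre $X_0$ has isolated singularities.

\st{Lemma 5.1.} {\it Let $\Delta$ be the sum of a rational multiple of $X_0$
and an effective boundary of relative class $cH$, with $c<2$. Suppose that
$(\XX,\Delta)$ is lc at all but finitely many points of $X_0$. Let $u$ be a
valuation centred at $q\in X_0$. Let $z_1,\dots,z_N\in{\mathfrak m}_q$ and
$\rho>0$ satisfy
$$
u\Bigl(\frac{d\pi}\pi\wedge dz_1\wedge\dots\wedge dz_N\Bigr)
<\rho\,\bigl(u(\Delta)-A(u)\bigr).
$$
Then one can give $N$ variables positive weights with sum $\rho$ so that at
most $\binom{M+1}{j+1}$ monomials have weight $\leq1$.}

\st{Proof.} Multiplying $\Delta$ by $1-\eta$, we may replace lc by klt. Write
$\Delta=\Delta'-kX_0$, with $\Delta'$ effective and $k\geq0$ an integer. Put
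$\JJ=\JJ(\Delta')$ and ${\mathfrak b}=(\JJ:\pi^k)$. Then $\OO/{\mathfrak b}$ is
finite over $C$, and multiplication by $\pi^k$ embeds it in $\OO/\JJ$. Also
$u({\mathfrak b})>\lambda$, where $\lambda=u(\Delta)-A(u)$.

Since $K_{\XX/C}=(j-1)H$, Nadel vanishing gives $R^1\varphi_*\JJ(j+1)=0$. So
$\varphi_*((\OO/\JJ)(j+1))$ is generated by $\binom{M+1}{j+1}$ elements. Over a
discrete valuation ring, the same then holds for all its subquotients. It
therefore holds in turn for $\OO/{\mathfrak b}$, for $\OO_q/\{u>\lambda\}$, and
for $\CC[\pi,z]/{\mathfrak a}$, where
${\mathfrak a}=\CC[\pi,z]\cap\{u>\lambda\}$. Thus the ideal
${\mathfrak a}_0={\mathfrak a}|_{\pi=0}\subset\CC[z]$ has colength at most
$\binom{M+1}{j+1}$.

Logarithmic forms pull back to logarithmic forms. So the restriction of $u$ to
$\CC(\pi,z)$ shows that $({\mathbb A}^{N+1},\{\pi=0\}+\rho\,{\mathfrak a})$ is
not lc. By inversion of adjunction, ${\mathfrak a}_0$ has lc threshold less
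than $\rho$. A monomial initial ideal of ${\mathfrak a}_0$ has the same
colength and no larger threshold. Its threshold is computed by monomial
valuations \cite[Section 9.3]{Laz}. Hence, for some positive weights with sum
$\rho$, all its monomials have weight greater than one. Q.E.D.

\st{Lemma 5.2.} {\it If $N\geq9$ variables have positive weights with sum $3$,
then more than $\binom{N+4}2$ monomials have weight $\leq1$.}

\st{Proof.} Let $z_i$ have weight $a_i$, with $a_1\leq\dots\leq a_N$.

Suppose that $a_{N-1}\leq\frac12$. Then the $\binom{N+1}2$ monomials of degree
at most two in $z_1,\dots,z_{N-1}$ qualify. Among any three disjoint triples of
variables, one has weight at most one. So at least a third of the square-free
cubic monomials qualify. So does $z_1^2z_i$ for $i\leq N-2$, because
$6a_1+3a_i\leq3$. The total exceeds $\binom{N+4}2$ by at least
$\frac13\binom N3-2N-8>0$.

Otherwise $a_1+\dots+a_{N-2}<2$. Pairing complementary subsets, we find
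$2^{N-3}$ square-free monomials, which suffices for $N\geq10$. For $N=9$ we
also have $z_i^2$ for $i\leq4$, and $z_i^2z_k$ for $i\leq2$, $k\leq6$, because
$4a_4<2$ and $4a_2+2a_6<2$. This gives $64+4+12>78$. Q.E.D.

\sub{5.3. Log canonicity outside a finite set.} Let $(C,0)\to(\PP^1,p)$ be
non-constant. Let $\XX\subset V^+\times_{\PP^1}C$ be cut out by a family of
hyperplanes whose member over $0$ is general, or general through a given point.
This is a family as in Subsection 5.2, with $j=1$. For a valuation $u$ on $\XX$
put $A^\circ(u)=A(u)-u(\pi)$.

\st{Proposition 5.2.} {\it The pair
$(\XX,\frac43\Sigma^++X_0-\frac13l_p\dv t)$ is lc at all but finitely many
points of $X_0$.}

\st{Proof.} By (S3), the bounds (\ref{mults}) pass to $X_0$, where they hold
outside a finite set and outside a curve, respectively. The vertical part of
the self-intersection on $\XX$ is $\ord_0(t)$ times the section of $Z_p$.

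Let $u$ be centred at a smooth point of $X_0$ where all three bounds hold. Use
general coordinates on $X_0$, followed by $\pi$. The divisor of the resultant
in Lemma 3.1(b) is the direct image of the self-intersection. Its vertical part
has value at most $l_pu(t)$. By Lemma 3.1(a), its horizontal part has value at
most $w_2$. So $u(\Sigma^+)^2\leq w_1(l_pu(t)+w_2)$, and hence
$$
2u(\Sigma^+)\leq A^\circ(u)+l_pu(t).
$$
Thus $\Delta_2=2\Sigma^++X_0-l_p\dv t$ is lc at the points of $X_0$ outside a
curve.

Suppose that the proposition fails, and cut by one more general hyperplane. On
the new family, with $j=2$, the boundary $\Delta_2$ is lc at all but finitely
many points of the special fibre. There is also a valuation $u$ with
$$
3A^\circ(u)+l_pu(t)<4u(\Sigma^+),
$$
centred at a smooth point of that fibre where $\Sigma^+$ restricts with
multiplicity at most one. Take coordinates $y_1,\dots,y_{M-3},\pi$ as before.
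Then $w_1\geq u(\Sigma^+)$, so
$$
u(\Delta_2)-A(u)=2u(\Sigma^+)-l_pu(t)-A^\circ(u)>2\,(A^\circ(u)-w_1).
$$
The last bracket is the value of
$\frac{d\pi}\pi\wedge dy_2\wedge\dots\wedge dy_{M-3}$.

After slightly decreasing the coefficient of $\Sigma^+$, we can apply Lemma 5.1
with $N=M-4$ and $\rho=\frac12$. But for weights with sum $\frac12$, every
monomial with all exponents at most two has weight at most one. Since
$3^{M-4}>\binom{M+1}3$, this is a contradiction. Q.E.D.

\sub{5.4. Proof of Proposition 5.1.} Suppose that $E$ violates (\ref{rel}). The
pair $(V^+,\Sigma^+)$ is canonical at smooth points where $\Sigma^+$ has
multiplicity at most one. So, by (\ref{mults}), the centre $Q$ of $E$ meets
each fibre in dimension at most one.

If $Q$ is vertical, let $F_p$ be the fibre containing it. Otherwise take $p$
general, so that $\gamma_p=0$. On a family $\XX$ as in Subsection 5.3, put
$$
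\Delta=\tfrac43\Sigma^++X_0-\bigl(1+\tfrac43\gamma_p\bigr)\dv t .
$$
Since $1+\frac43\gamma_p\geq\frac13l_p$, it is lc at all but finitely many
points of $X_0$. By Lemma 5.2, it suffices to satisfy the hypotheses of
Lemma 5.1 with $j=1$, $N=M-3$ and $\rho=3$.

If $Q$ is vertical, put $v=\ord_E$. Otherwise let $v$ be monomial along a
component of $E\cap F_p$ on a resolution, with weight $1$ on $E$ and a small
weight on $F_p$. In both cases, writing $A=A(v)$, we have
\begin{equation}\label{bad}
\tau:=v(\Sigma^+)-\gamma_pv(t)>A-1 .
\end{equation}

{\it Case 1: $Q\cap F_p$ is a curve.} Let $\XX$ be cut out by a constant general
hyperplane. Then $v$ induces a valuation $u$ on $\XX$ with the same log
discrepancy and the same values on $\Sigma^+$ and $t$. It is centred at a
smooth point $q$ of $X_0$. Take general coordinates $y_1,\dots,y_{M-2}$ on
$X_0$, followed by $t$.

We claim that $w_1+u(t)\geq2$. For vertical $Q$, both terms are positive
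integers. For horizontal $Q$, the restriction $\Sigma^+|_{X_0}$ is mobile, so
its multiplicity at $q$ is at most $\sqrt M$. Then
$w_1\geq\tau/\sqrt M>(M-3)/\sqrt M>2$. In both cases, therefore,
$$
u\Bigl(\frac{dt}t\wedge dy_2\wedge\dots\wedge dy_{M-2}\Bigr)\leq A-2 .
$$

After an \'etale base change, $Q\cap\XX$ is near $q$ a point or a section. Add
to $\Delta$ the system of relative hyperplanes containing it, with coefficient
$\frac23-\eta$. This system has value at least one, and $q$ is its only base
point on $X_0$. The new boundary $\Delta'$ has relative class $(2-\eta)H$. For
small $\eta$, inequality (\ref{bad}) gives
$$
u(\Delta')-A(u)\geq\tfrac43\tau+\tfrac23-\eta-A>\tfrac13(A-2).
$$
So Lemma 5.1 applies, and we have a contradiction.

\vspace{0.1cm}
{\it Case 2: $Q\cap F_p$ is finite.} Now $v$ is centred at a point $x$, which
may be singular on $F_p$ and on $V^+$. We choose the family of hyperplanes to
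fit $v$. Let $s=\ell/\ell_0$ be a general affine linear function vanishing at
$x$, and extend $v$ to an algebraic closure of $\CC(V)$.

The restriction of $v$ to $\CC(t,s)$ is divisorial, so some element of this
field has transcendental residue. Factor it into linear factors in $s$. We find
$a,b$ algebraic over $\CC(t)$ such that $\xi=(s-a)/b$ has value zero and
transcendental residue. It follows that $v(b)\geq v(s-a')$ for every $a'$
algebraic over $\CC(t)$. Hence
$$
v(b)\geq1 .
$$
Indeed, if $Q$ is a point take $a'=0$. If $Q$ is a curve, take for $a'$ a long
truncation of the expansion of $s|_Q$ in powers of $t$.

Let $(C,0)$ be the curve germ defined by $v$ on $\CC(t,a,b)$. Both $a$ and $b$
vanish at $0$. For general $\theta\in\CC$ put $\XX=\{s=a+\theta b\}$; its
special fibre is $F_p\cap\{s=0\}$. On a resolution of $V^+\times_{\PP^1}C$, the
valuation $v$ is given by a divisor $E'$. The strict transform $\{\xi=\theta\}$
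of $\XX$ meets $E'$ transversally. A component of the intersection defines a
valuation $u$ on $\XX$, centred at $x$, with the same values on $t$ and
$\Sigma^+$ as $v$. For any given form $\omega$ and general $\theta$, we have
$u(\omega|_{\XX})=v(d\xi\wedge\omega)$.

If $\Omega$ generates $K_{V^+}$ at $x$, then the residue of
$\Omega/(tb(\xi-\theta))$ generates $K_{\XX}+X_0$. So
$A^\circ(u)=A-v(t)-v(b)$, and (\ref{bad}) gives
\begin{equation}\label{depth}
u(\Delta)-A(u)=\tfrac43\tau-A+v(b)>\tfrac13(A-1).
\end{equation}

It remains to find the functions $z_i$. Choose local coordinates
$y_1,\dots,y_{M-1},s$ on $V$ at the image of $x$, with all $y_i$ vanishing on
the image of $Q$. Then $v(dy_i)\geq1$. If $x\in E_B$, take for $y_1$ the
equation of a general member of the pencil. We may then take
$$
\Omega=\alpha\wedge dy_2\wedge\dots\wedge dy_{M-1}\wedge ds,
$$
where $\alpha=dy_1/y_1$ if $x\in E_B$, and $\alpha=dy_1$ otherwise. In both
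cases $v(\alpha)\geq0$.

The forms $dt/t$ and $d\xi$ span a direct summand of the module of logarithmic
$1$-forms along $E'$, and this summand contains $ds$. Choose a basis $e',e''$
of it such that $ds$ is a multiple of $e'$, and extend it to a basis of the
whole module. From $v(\Omega)=A$ we get
$$
v(e'\wedge dy_2\wedge\dots\wedge dy_{M-1})\leq A .
$$
So, modulo $e'$, some maximal minor of the matrix with columns
$dy_2,\dots,dy_{M-1}$ has value at most $A$. Expand it along the row of $e''$,
or along any row if that row does not occur. All entries have value at least
one. Hence some $M-3$ of the $y_i$, call them $z_1,\dots,z_{M-3}$, satisfy
$$
u\Bigl(\frac{dt}t\wedge dz_1\wedge\dots\wedge dz_{M-3}\Bigr)
=v(e'\wedge e''\wedge dz_1\wedge\dots\wedge dz_{M-3})\leq A-1 .
$$
By (\ref{depth}), Lemma 5.1 applies again and contradicts Lemma 5.2.

This proves Proposition 5.1, and with it Theorems 4 and 1. Q.E.D.

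\end{document}
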